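\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\step}[2]{\smallskip\emph{Step #1 -- #2:}}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Median Filters and Thresholding]{Strong Convergence of Median Filters and of the Thresholding Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kr\"amer and Laux proved the convergence of energies for a continuous-time median filter with well-prepared data, and conjectured it for the thresholding scheme with generic data. We prove this conjecture in every dimension. For almost every level set of a smooth function, the thresholding energies converge to the perimeter of the level-set flow, at all times and without passing to a subsequence. In $\R^3$ the same holds for every smooth surface until its flow fattens. For the median filter, continuous or discrete in time, the energies converge for all compactly supported continuous data of bounded variation. We also show that almost every level set of mean curvature flow satisfies the energy identity, and hence has no mass drop.

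\medskip
\noindent\textbf{Mathematical Subject Classification (MSC2020)}: 53E10; 35D40 (Primary); 49Q20; 65M12 (Secondary).
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The thresholding scheme of Merriman, Bence, and Osher~\cite{MBO} moves a set by convolving its characteristic function with the heat kernel and cutting the result at $\frac12$. Applied to all super-level sets of an image at once, it is the Gaussian median filter~\cite{EGL}. Both schemes converge to level-set mean curvature flow~\cite{Evans,BG,IPS}, and both dissipate an energy that approximates interfacial area~\cite{EO,EGL}. The convergence is called \emph{strong} if this energy converges too, which rules out layers of interface collapsing onto each other. Strong convergence is the standing hypothesis in the work of Laux and Otto~\cite{LOBV,LOBrakke,LODG}.

\medskip

Our main result is that thresholding converges strongly for generic smooth initial sets in all dimensions. This was conjectured by Kr\"amer and Laux~\cite{KL}. Their main theorem is strong convergence, at almost every time, of a continuous-time median filter whose initial non-local curvature is bounded in $L^1$. We remove the assumptions on the curvature and the smoothness of the data from that theorem, obtain convergence at every time, and extend it to the classical filter.

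\medskip

For thresholding, strong convergence was known for smooth flows by Swartz and Yip~\cite{SY} and for mean convex sets by Fuchs and Laux~\cite{FL}. The latter has a counterpart for the Almgren--Taylor--Wang scheme, due to De Philippis and Laux~\cite{DPL}. De Gennaro and Stuvard~\cite{DGS} recently showed that, for $d\le7$, the limits of that scheme are Brakke flows, and that its perimeters converge if the initial entropy is below two.

\medskip

Our proof needs a new fact about the limit. Evans and Spruck~\cite{ES4} showed that almost every level set is a unit density Brakke flow, and Ullrich and Laux~\cite{UL} that it is a $BV$ solution. Both results bound the dissipation by the loss of area. We prove that the two are equal. This identity was known for mean convex flows by Metzger and Schulze~\cite{MS}, and under assumptions on the singularities by Payne~\cite{Payne}.

\medskip

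Several of our tools come from earlier work. The sign relation between non-local curvature and velocity is from~\cite{KL}, and two-step energies are classical for threshold networks~\cite{GFP}. The noncollapsing argument is due to Andrews~\cite{Andrews}; Haslhofer and Kleiner~\cite{HK} passed it to mean convex level-set flow by regularization. The first variation of the thresholding energy and the splitting of its dissipation into two halves go back to~\cite{LOBV,LOBrakke,LODG}. As in~\cite{DGS}, we estimate both halves with transported competitors and then optimize over vector fields.

\section{Main Results}

Let $d\ge2$, $G_h(z)=(4\pi h)^{-d/2}e^{-|z|^2/4h}$, $G=G_1$, and $c_0=1/\sqrt\pi$. We write $P$ for the perimeter and set
\[
 J_h(v,w)=\frac1{\sqrt h}\iint G_h(x-y)|v(x)-w(y)|\,dx\,dy,\quad
 E_h(v)=J_h(v,v),\quad E(v)=2c_0\int|\nabla v|.
\]
Given $u_0\in C_c(\R^d)$, let $u$ be the viscosity solution~\cite{ES1} of
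\[
 \partial_tu=|\nabla u|\,\nabla\cdot\frac{\nabla u}{|\nabla u|},\qquad u(0)=u_0.
\]
For $c>0$ put $\Omega_c(t)=\{u(t)>c\}$ and $\Gamma_c(t)=\{u(t)=c\}$. The thresholding scheme starting from $\Omega_c(0)$ is
\begin{equation}\label{eq:mbo}
 \chi^0=\chi_{\Omega_c(0)},\qquad \chi^{n+1}=\chi_{\{G_h*\chi^n>1/2\}},\qquad \chi_h(t)=\chi^{\lfloor t/h\rfloor}.
\end{equation}

\begin{theorem}[Generic Strong Convergence]\label{thm:mbo}
Let $u_0\in C_c^\infty(\R^d)$. For a.e.\ $c>0$, the scheme~\eqref{eq:mbo} satisfies
\begin{equation}\label{eq:strong}
 \lim_{h\downarrow0}E_h(\chi_h(t))=2c_0P(\Omega_c(t))
\end{equation}
locally uniformly in $t\in[0,\infty)$.
\end{theorem}

The exceptional set of levels does not depend on $t$ or on a sequence of time steps. For instance, the theorem applies to almost all parallel sets near any bounded smooth domain. Integrating~\eqref{eq:strong} in time gives the hypothesis of~\cite{LOBV,LOBrakke,LODG}, which is stated there on the torus. In dimension three, the regularity theory of Bamler and Kleiner~\cite{BK} allows us to drop genericity.

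\begin{theorem}[Dimension Three]\label{thm:three}
Let $d=3$, $u_0\in C_c(\R^3)$, and $c>0$. Suppose that $\Omega_c(0)$ is a smooth domain with boundary $\Gamma_c(0)$, and that $\Gamma_c(t)$ has empty interior for all $t<T$. Then~\eqref{eq:strong} holds locally uniformly in $t\in[0,T)$.
\end{theorem}

Next, let $\med_hv(x)$ be the minimizer of $s\mapsto\int G_h(x-y)|s-v(y)|\,dy$. The classical and the continuous median filter start from $u_0$ and are given by
\begin{gather}
 u^{n+1}=\med_hu^n,\qquad u_h(t)=u^{\lfloor t/h\rfloor},\label{eq:classical}\\
 \partial_tu_h=\frac{\med_hu_h-u_h}{h}.\label{eq:continuous}
\end{gather}

\begin{theorem}[Median Filters]\label{thm:median}
Let $u_0\in C_c(\R^d)\cap BV(\R^d)$, and let $u_h$ be given by~\eqref{eq:classical} or by~\eqref{eq:continuous}. Then $E_h(u_h(t))\to E(u(t))$ as $h\downarrow0$, locally uniformly in $t\in[0,\infty)$.
\end{theorem}

This contains \cite[Theorem~1]{KL} after subtracting a constant from $u_0$. To state the energy identity we use a pointwise notion of curvature.

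\begin{definition}
A point $x_0\in\Gamma_c(t)$ is \emph{regular} if there is a quadratic polynomial $\psi$ with $\psi(x_0)=0$ and $|\nabla\psi(x_0)|=1$ such that, for every $\eta>0$ and all $x$ sufficiently close to $x_0$,
\[
 \pm\psi(x)>\eta|x-x_0|^2\quad\Longrightarrow\quad\pm(u(x,t)-c)>0 .
\]
The normal $\nu=\nabla\psi(x_0)$ and the mean curvature $H=-(I-\nu\otimes\nu):\nabla^2\psi$ at $x_0$ do not depend on the choice of $\psi$.
\end{definition}

\begin{theorem}[Energy Identity]\label{thm:identity}
Let $u_0\in C_c^\infty(\R^d)$. For a.e.\ $c>0$ the following holds. For a.e.\ $t$, $\Haus^{d-1}$-a.e.\ point of $\Gamma_c(t)$ is regular. For every $t\geq0$ we have $|\Gamma_c(t)|=0$ and
\begin{equation}\label{eq:identity}
 P(\Omega_c(t))+\int_0^t\int_{\partial^*\Omega_c(s)}H^2\,d\Haus^{d-1}ds=P(\Omega_c(0)).
\end{equation}
\end{theorem}

We do not prove~\eqref{eq:strong} for \emph{every} non-fattening flow when $d\ge4$. Proposition~\ref{prop:diss} reduces that statement to the conclusions of Theorem~\ref{thm:identity} for the given level. These include the absence of mass drop, which is a long-standing conjecture for non-fattening flows, see~\cite{Payne}.

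Section~\ref{sec:idea} explains the ideas. Theorem~\ref{thm:median} is proved in Section~\ref{sec:median}, Theorem~\ref{thm:identity} in Section~\ref{sec:identity}, and Theorems~\ref{thm:mbo} and~\ref{thm:three} in Section~\ref{sec:mbo}. Auxiliary lemmas are collected in Sections~\ref{sec:properties} and~\ref{sec:initial}.

\section{Idea of Proof}\label{sec:idea}

For median filters, we ask how much energy can be saved by changing a function by at most $\delta$ in the supremum norm. This \emph{defect} turns out to decrease along both filters. For small $\delta$ it is small initially, by lower semicontinuity alone. As the limit $u(t)$ is an admissible competitor for $u_h(t)$, the upper bound on the energy follows.

By the coarea formula, this gives convergence of the thresholding energies in $L^1$ with respect to the level $c$. But it only gives convergence for a.e.\ $c$ along subsequences. To treat a fixed level we show two things: the scheme dissipates at least $\iint H^2$, and the limit loses exactly $\iint H^2$. Then no energy is left for additional layers.

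The first statement rests on the fact that the stress tensor of the thresholding energy is asymptotically non-negative, by the triangle inequality. For the second, we differentiate $E_h(u(t))$ along the limit flow, which gives $\int H_h[u]\,\partial_tu$ with the non-local curvature
\[
 H_h[v](x)=\frac2{\sqrt h}\int G_h(x-y)\sign\big(v(x)-v(y)\big)\,dy .
\]
Formally, $1/|\nabla u|$ is a positive solution of the linearized flow. So Andrews' estimate gives balls of radius comparable to $|\nabla u|$ on both sides of each level set, without any mean convexity. Hence
\[
 |H_h[u]\,\partial_tu|\lesssim\frac{|\partial_tu|}{|\nabla u|}=|H|.
\]
The right-hand side is integrable by the $L^1$ estimate of Evans and Spruck, and dominated convergence applies.

\section{Energy Convergence for Median Filters}\label{sec:median}

Fix an open ball containing $\supp u_0$, and let $\X$ be the space of continuous functions vanishing outside it, with the supremum norm. By Lemma~\ref{lem:median}, $u_h(t)$ and $u(t)$ belong to $\X$. For $\delta>0$ we define the defects
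\[
 D_h^\delta(v)=E_h(v)-\inf E_h(\tilde v),\qquad
 D_h^\delta(v,w)=J_h(v,w)-\inf J_h(\tilde v,\tilde w),
\]
where $\tilde v,\tilde w\in\X$ satisfy $|\tilde v-v|\le\delta$ and $|\tilde w-w|\le\delta$. Clearly $D_h^\delta(v)\le D_h^\delta(v,v)$.

By the convexity of the modulus and by the chain rule,
\begin{equation}\label{eq:chain}
 E_h(v)-E_h(v')\le\int H_h[v](v-v')\,dx,\qquad
 \frac{d}{dt}E_h(v(t))=\int H_h[v]\,\partial_tv\,dx .
\end{equation}
The second formula holds for a.e.\ $t$ if $v$ is Lipschitz in time with values in $\X$.

\begin{proposition}[Monotonicity of the Defect]\label{prop:defect}
Along~\eqref{eq:continuous}, $E_h(u_h(t))$ and $D_h^\delta(u_h(t))$ are non-increasing. Along~\eqref{eq:classical}, with $u^{-1}:=u_0$, the sequence $D_h^\delta(u^n,u^{n-1})$ is non-increasing, and
\begin{equation}\label{eq:twostep}
 E_h(u^n)\le J_h(u^n,u^{n-1})\le E_h(u^{n-1}).
\end{equation}
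\end{proposition}

\begin{proof}
\step{1}{A Static Inequality} Write $a_-=\max\{-a,0\}$. We claim that for $v,v'\in\X$
\begin{equation}\label{eq:static}
 D_h^\delta(v')-D_h^\delta(v)\le E_h(v')-E_h(v)+\int\big(H_h[v](v'-v)\big)_-\,dx .
\end{equation}
Let $\tilde v'$ be a competitor for $v'$, and let $\tilde v$ be its pointwise projection onto $[v-\delta,v+\delta]$. Suppose $\tilde v'(x)>\tilde v(x)$. Then $\tilde v(x)=v(x)+\delta$, so $\tilde v(x)-\tilde v(y)\ge v(x)-v(y)$ for all $y$, and thus $H_h[\tilde v](x)\ge H_h[v](x)$. Moreover $0<\tilde v'-\tilde v\le v'-v$ at $x$. Therefore, at $x$,
\[
 H_h[\tilde v](\tilde v-\tilde v')\le\big(H_h[v](v'-v)\big)_- .
\]
The same holds where $\tilde v'<\tilde v$, by symmetry, and trivially where $\tilde v'=\tilde v$. By~\eqref{eq:chain}, $E_h(\tilde v)-E_h(\tilde v')$ is at most the integral in~\eqref{eq:static}. Taking the infimum over $\tilde v'$ proves the claim.

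\step{2}{The Continuous Filter} If $\med_hv(x)>v(x)$, the set $\{v\le v(x)\}$ has at most half of the mass of $G_h(x-\cdot)$, so $H_h[v](x)\le0$. Together with the symmetric case this gives $H_h[u_h]\,\partial_tu_h\le0$. Hence the energy is non-increasing.

The function $t\mapsto D_h^\delta(u_h(t))$ is locally Lipschitz, since $E_h$ is Lipschitz on $\X$. Apply~\eqref{eq:static} to $v=u_h(t)$ and $v'=u_h(t+s)$, divide by $s$, and let $s\downarrow0$. For a.e.\ $t$ we obtain
\[
 \frac d{dt}D_h^\delta(u_h)\le\int H_h[u_h]\,\partial_tu_h+\big(H_h[u_h]\,\partial_tu_h\big)_-\,dx=0 .
\]

\step{3}{The Classical Filter} Let $v,w\in\X$ and $m=\med_hw$. We show $D_h^\delta(m,w)\le D_h^\delta(v,w)$, which gives the monotonicity since the defect is symmetric. Let $(\tilde m,\tilde w)$ be a competitor for $(m,w)$, and let $\tilde v$ be the projection of $\tilde m$ onto $[v-\delta,v+\delta]$. Fix $x$, omit it as an argument of $v,\tilde v,m,\tilde m$, and put
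\[
 \phi(s)=\int G_h(x-y)|s-w(y)|\,dy,\qquad\tilde\phi(s)=\int G_h(x-y)|s-\tilde w(y)|\,dy .
\]
Then $\phi'(s-\delta)\le\tilde\phi'(s)\le\phi'(s+\delta)$ for a.e.\ $s$, and $m$ minimizes $\phi$. If $\tilde m<\tilde v$, then $\tilde v=v-\delta$ and
\[
 \tilde\phi(\tilde v)-\tilde\phi(\tilde m)\le\int_{\tilde m}^{v-\delta}\phi'(s+\delta)\,ds=\phi(v)-\phi(\tilde m+\delta)\le\phi(v)-\phi(m).
\]
The resulting inequality also holds if $\tilde m>\tilde v$, by symmetry, and if $\tilde m=\tilde v$. Integration in $x$ gives
\[
 J_h(\tilde v,\tilde w)-J_h(\tilde m,\tilde w)\le J_h(v,w)-J_h(m,w),
\]
and we take the infimum over $(\tilde m,\tilde w)$.

The second inequality in~\eqref{eq:twostep} is the minimality of the median. The first follows from the second and Lemma~\ref{lem:energy}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:median}]
We first claim that
\begin{equation}\label{eq:initial}
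 \lim_{\delta\downarrow0}\limsup_{h\downarrow0}D_h^\delta(u_0,u_0)=0 .
\end{equation}
Otherwise there are $\eta>0$, $h_k\to0$, and $v_k,w_k\to u_0$ in $\X$ with $J_{h_k}(v_k,w_k)\le E_{h_k}(u_0)-\eta$. Parts (i) and (iii) of Lemma~\ref{lem:energy} then give $E_{4h_k}(w_k)\le E(u_0)-\eta$, which contradicts part (ii).

Now let $t_h\to t$. By Lemma~\ref{lem:median}, $u_h(t_h)\to u(t)$ in $\X$. For the classical filter, the preceding iterate has the same limit. Lower semicontinuity gives
\[
 E(u(t))\le\liminf_{h\downarrow0}E_h(u_h(t_h))\le E(u_0).
\]
For fixed $\delta$ and small $h$, the function $u(t)$, or the pair $(u(t),u(t))$, is a competitor in the defect at time $t_h$. Proposition~\ref{prop:defect} therefore yields, for both filters,
\[
 E_h(u_h(t_h))\le E_h(u(t))+D_h^\delta(u_0,u_0)\le E(u(t))+D_h^\delta(u_0,u_0).
\]
By~\eqref{eq:initial}, $E_h(u_h(t_h))\to E(u(t))$. As this holds for all sequences $t_h\to t$, the limit is continuous in $t$ and the convergence is locally uniform.
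\end{proof}

\section{Energy Identity for Generic Level Sets}\label{sec:identity}

Fix $T<\infty$. By Lemma~\ref{lem:prepared} we may assume in this section that $0\le u_0\in C_c^\infty(\R^d)$ satisfies
\begin{equation}\label{eq:prepared}
 \sup_{0<\eps\le1}\int\Big|\nabla\cdot\frac{\nabla u_0}{\sqrt{\eps^2+|\nabla u_0|^2}}\Big|\,dx<\infty,\qquad P_0:=\sup_{c>0}P(\Omega_c(0))<\infty .
\end{equation}
Let $u^\eps$ be the smooth solution, with initial datum $u_0$, of
\[
 \partial_tu^\eps=-g^\eps H^\eps,\qquad g^\eps=\sqrt{\eps^2+|\nabla u^\eps|^2},\qquad H^\eps=-\nabla\cdot\frac{\nabla u^\eps}{g^\eps}.
\]
We use the following results of Evans and Spruck~\cite{ES1,ES4}. All of them are stated in~\cite[Sections~3 and~4]{UL}.
\begin{enumerate}
\item[(a)] The functions $u^\eps,\nabla u^\eps,\partial_tu^\eps$ are uniformly bounded, and $u^\eps\to u$ locally uniformly. In particular $u$ is Lipschitz.
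\item[(b)] $\sup_{\eps\le1}\sup_{t\le T}\int|H^\eps|\,dx<\infty$.
\item[(c)] $\partial_tu=0$ a.e.\ on $\{\nabla u=0\}$.
\item[(d)] Put $\nu=\nabla u/|\nabla u|$ and $V=-\partial_tu/|\nabla u|$. For a.e.\ $(c,t)$ and all $\xi\in C_c^1(\R^d;\R^d)$,
\begin{gather*}
 \int_{\Gamma_c(t)}(I-\nu\otimes\nu):\nabla\xi\,d\Haus^{d-1}=-\int_{\Gamma_c(t)}V\nu\cdot\xi\,d\Haus^{d-1},\\
 \Haus^{d-1}(\Gamma_c(t))+\int_0^t\int_{\Gamma_c(s)}V^2\,d\Haus^{d-1}ds\le P(\Omega_c(0)).
\end{gather*}
\end{enumerate}

The next estimate is \cite[Remark~(7)]{Andrews} for the graph of $u^\eps/\eps$. Since this graph is not compact, we include the proof.

\begin{proposition}[Noncollapsing]\label{prop:noncollapse}
Let $\Lambda>\|\nabla^2u_0\|_\infty$. For all $x,y$, at every time $t\le T$,
\[
 \big|u^\eps(y)-u^\eps(x)-\nabla u^\eps(x)\cdot(y-x)\big|\le\frac\Lambda2\Big(|y-x|^2+\frac{|u^\eps(y)-u^\eps(x)|^2}{\eps^2}\Big).
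\]
\end{proposition}

\begin{proof}
For fixed $\eps$ the equation is uniformly parabolic, of the form $\partial_tu^\eps=a:\nabla^2u^\eps$ with $0<a\le I$. So all derivatives of $u^\eps$ are bounded for $t\le T$. The barriers $\pm Ce^{t-e\cdot x}$, $|e|=1$, and interpolation show that $\nabla^2u^\eps\to0$ as $|x|\to\infty$, uniformly in $t\le T$.

The graphs $M_t\subset\R^{d+1}$ of $u^\eps/\eps$ move by mean curvature. Let $N=\pm(-\nabla u^\eps,\eps)/g^\eps$, with either sign, and let $A$ be the second fundamental form, with eigenvalues $\kappa_i$. In the normal parametrization $X$ we have
\[
 (\partial_t-\Delta)X=0,\qquad(\partial_t-\Delta)N=|A|^2N,\qquad(\nabla_t-\Delta)A=|A|^2A.
\]
For $\eta>0$, the function $\Phi=\Lambda e^{\eta t}/g^\eps$ is a multiple of $e^{\eta t}N_{d+1}$. Hence $(\partial_t-\Delta)\Phi=(|A|^2+\eta)\Phi$. The tensor $\Phi I-A$ is positive at $t=0$ and near infinity. By the maximum principle it is uniformly positive for $t\le T$.

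For $X,Y\in M_t$ put $W=Y-X$ and
\[
 Z=\tfrac12\Phi(X)|W|^2-W\cdot N(X).
\]
It suffices to show $Z>0$ for $X\neq Y$, and then to let $\eta\downarrow0$. This is true at $t=0$. By the above it is also true, uniformly in $t\le T$, if $|W|$ is small, if $|W|$ is large, or if $|X|$ is large. If it fails, there is thus a first time $t>0$ at which $Z$ has a zero with $\ell=|W|>0$, and this zero is a spatial minimum.

Let $\omega=W/\ell$. Choose an orthonormal basis $e_i$ of $T_XM_t$ with $\partial_iN=-\kappa_ie_i$, and put $\omega_i=\omega\cdot e_i$. From $Z=0$ and $\nabla_YZ=0$ we see that $N-\Phi W=N-2(N\cdot\omega)\omega$ is normal to $M_t$ at $Y$. So the reflected vectors $e_i-2\omega_i\omega$ form an orthonormal basis of $T_YM_t$. From $\nabla_XZ=0$ we get $\ell\,\partial_i\Phi=2(\Phi-\kappa_i)\omega_i$.

In normal coordinates for these two bases, let $\nabla_i=\partial_{x_i}+\partial_{y_i}$ and $\mathcal L=\partial_t-\sum_i\nabla_i^2$. Then $\nabla_iW=-2\omega_i\omega$ and $\mathcal LW=0$, so that
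\begin{align*}
 \mathcal LZ&=|A|^2Z+\tfrac\eta2\Phi\ell^2+\sum_i\big(4\ell\omega_i\partial_i\Phi-4\Phi\omega_i^2+4\kappa_i\omega_i^2\big)\\
 &=\tfrac\eta2\Phi\ell^2+4\sum_i(\Phi-\kappa_i)\omega_i^2>0 .
\end{align*}
But $\mathcal LZ\le0$ at a first zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
We say that a property holds \emph{generically} if it holds $|\nabla u|\,dx\,dt$-a.e. By the coarea formula, this means for a.e.\ $(c,t)$ at $\Haus^{d-1}$-a.e.\ point of $\Gamma_c(t)$. The coarea formula also shows that $\Gamma_c(t)$ and $\partial^*\Omega_c(t)$ agree up to an $\Haus^{d-1}$-null set for a.e.\ $(c,t)$.

\step{1}{Touching Balls} Let $p=\nabla u^\eps(x,t)\ne0$. By Proposition~\ref{prop:noncollapse}, the level set of $u^\eps(t)$ through $x$ misses the two open balls
\[
 B^\pm=B_{|p|/\Lambda}(x\pm p/\Lambda).
\]
Hence $\pm(u^\eps-u^\eps(x))>0$ on $B^\pm$. Define
\[
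 g^*(x,t)=\limsup_{\eps\downarrow0,\ (x',t')\to(x,t)}|\nabla u^\eps(x',t')| .
\]
Then $g^*\ge|\nabla u|$ wherever $u(t)$ is differentiable, so $g^*>0$ generically. If $g^*(x,t)>0$, passing to the limit gives a vector $p$ with $|p|=g^*(x,t)$ such that $\pm(u-u(x))\ge0$ on $B^\pm$ at time $t$.

Every local extremal value of $u(t)$ is its maximum or minimum over a closed ball with rational center and radius. So there are only countably many such values. If $c=u(x,t)$ is not one of them, then
\begin{equation}\label{eq:balls}
 \pm(u(t)-c)>0\quad\text{on }B^\pm .
\end{equation}
In particular~\eqref{eq:balls} holds generically.

\step{2}{Regular Points} Fix $(c,t)$. The points of $\Gamma_c(t)$ satisfying~\eqref{eq:balls} can be split into countably many sets $K$ of the following kind: the radii are at least some $\rho>0$, the directions $p/|p|$ are within $\frac1{100}$ of a unit vector, and $\operatorname{diam}K\le\rho/100$. Shrink the balls to radius $\rho$, take that unit vector as vertical, and work in a cylinder of radius $\rho/10$ and height $\rho$ centered at a point of $K$.

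Let $\gamma^+$ be the infimum of the lower caps of the balls $B^+$, and $\gamma^-$ the supremum of the upper caps of the balls $B^-$. Both are Lipschitz, $\gamma^+$ is semiconcave, and $\gamma^-$ is semiconvex. We have $u>c$ above the graph of $\gamma^+$ and $u<c$ below the graph of $\gamma^-$. Hence $\gamma^-\le\gamma^+$, and $K$ lies on both graphs. By Alexandrov's theorem, at a.e.\ point of $\{\gamma^-=\gamma^+\}$ both functions have second-order expansions, and these agree at density points. So $\Haus^{d-1}$-a.e.\ point of $K$ is regular.

The set of regular points in space-time is a projection of a Borel set, hence measurable. We conclude that points are generically regular. Now apply Lemma~\ref{lem:locality} to the first identity in~(d), with $\mu$ the restriction of $\Haus^{d-1}$ to $\Gamma_c(t)$. It shows that, generically, the two definitions of $\nu$ agree and $V=H$. With Lemma~\ref{lem:curvature} we obtain, generically,
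\begin{equation}\label{eq:Hh}
 |H_h[u]|\le\frac{C\Lambda}{g^*}\quad\text{for all }h,\qquad \lim_{h\downarrow0}H_h[u]=2c_0H=2c_0V .
\end{equation}

\step{3}{An Integrable Majorant} By (b), along a subsequence, $|H^\eps|\,dx\,dt$ converges weakly-$*$ to a finite measure $M$ on $\R^d\times(0,T)$. Let $m\in L^1$ be the density of its absolutely continuous part. If $a>g^*(x,t)$, then $|\partial_tu^\eps|\le a|H^\eps|$ near $(x,t)$ for small $\eps$. So $\int_B|\partial_tu|\le aM(\overline B)$ for small space-time balls $B$ centered at $(x,t)$. Differentiation gives $|\partial_tu|\le g^*m$ a.e. By~\eqref{eq:Hh} and the coarea formula,
\begin{equation}\label{eq:majorant}
 |H_h[u]V|\le\frac{C\Lambda m}{|\nabla u|}\quad\text{generically},\qquad
 \int_0^T\int_{\Gamma_c(s)}\frac m{|\nabla u|}\,d\Haus^{d-1}ds<\infty\quad\text{for a.e.\ }c .
\end{equation}

\step{4}{Continuity in Time} Let $\Psi\in C^1(\R)$ be non-decreasing. By (c), (d), and the Cauchy--Schwarz inequality, for $s<t$,
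\[
 \int|\Psi(u(t))-\Psi(u(s))|\,dx\le\int_0^\infty\Psi'(c)\int_s^t\int_{\Gamma_c(r)}|V|\,d\Haus^{d-1}dr\,dc\le P_0\sqrt{t-s}\int\Psi' .
\]
Let $\Psi$ approximate the indicator of $(c,\infty)$ or of $[c,\infty)$. It follows that $\{u(t)>c\}$ and $\{u(t)\ge c\}$ are continuous in $L^1$ as functions of $t$, for every $c>0$. In particular $|\Gamma_c(t)|$ is continuous in $t$. For a.e.\ $c$ it vanishes for a.e.\ $t$, and hence for all $t$.

\step{5}{Conclusion} Let $\Psi\in C^1(\R)$ with $\Psi'>0$ and $\Psi(0)=0$, so that $H_h[\Psi(u)]=H_h[u]$. By~\eqref{eq:chain},
\[
 E_h(\Psi(u(t)))-E_h(\Psi(u_0))=\int_0^t\int H_h[u]\,\Psi'(u)\,\partial_tu\,dx\,ds .
\]
Use the layer-cake formula on the left, and (c) and the coarea formula on the right. Since $\Psi'$ is arbitrary, for a.e.\ $c>0$ we get
\[
 E_h(\chi_{\Omega_c(t)})-E_h(\chi_{\Omega_c(0)})=-\int_0^t\int_{\Gamma_c(s)}H_h[u]\,V\,d\Haus^{d-1}ds
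\]
for all rational $h$ and $t\le T$. By Step~4 this extends to all $t\le T$. Let $h\downarrow0$, using Lemma~\ref{lem:energy} on the left and \eqref{eq:Hh}, \eqref{eq:majorant}, and dominated convergence on the right. This gives~\eqref{eq:identity}.
\end{proof}

\section{Energy Convergence for Thresholding -- Proof of Main Result}\label{sec:mbo}

The following estimate concerns a single level and does not assume the convergence of energies.

\begin{proposition}[Sharp Dissipation]\label{prop:diss}
Let $u_0\in C_c(\R^d)$, $c>0$, and $P(\Omega_c(0))<\infty$. Suppose that for a.e.\ $t<T$ we have $|\Gamma_c(t)|=0$ and $\Haus^{d-1}$-a.e.\ point of $\Gamma_c(t)$ is regular. Then
\[
 \limsup_{h\downarrow0}E_h(\chi_h(T))+2c_0\int_0^T\int_{\partial^*\Omega_c(t)}H^2\,d\Haus^{d-1}dt\le2c_0P(\Omega_c(0))=:E_0 .
\]
\end{proposition}

\begin{proof}
\step{1}{The Two Halves of the Dissipation} Consider the scalar product $\langle v,w\rangle=\frac2{\sqrt h}\int v\,G_h*w$ and its norm $\|\cdot\|$. For characteristic functions of bounded sets,
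\begin{equation}\label{eq:bilinear}
\begin{aligned}
 J_h(\chi,\chi')&=\frac1{\sqrt h}\int(\chi+\chi')\,dx-\langle\chi,\chi'\rangle,\\
 \|\chi-\chi'\|^2&=2J_h(\chi,\chi')-E_h(\chi)-E_h(\chi').
\end{aligned}
\end{equation}
Thus $\chi^{n+1}$ minimizes $J_h(\cdot,\chi^n)$, and
\begin{equation}\label{eq:halves}
 E_h(\chi^n)-E_h(\chi^{n+1})=2\big(E_h(\chi^n)-J_h(\chi^{n+1},\chi^n)\big)+\|\chi^{n+1}-\chi^n\|^2 .
\end{equation}
Both terms on the right are non-negative, so $E_h(\chi^n)$ is non-increasing and at most $E_0$. Put
\[
 f_h(t,x,z)=\frac{|\chi_h(t,x+\sqrt hz)-\chi_h(t,x)|}{\sqrt h}.
\]
The function $F(z)=\int f_h(t,x,z)\,dx$ is subadditive, and $\int GF\le E_0$. Averaging $F(z)\le F(y)+F(z-y)$ over $y\in B_1$ bounds $F$ on $B_1$. Subadditivity then gives
\begin{equation}\label{eq:growth}
 \int f_h(t,x,z)\,dx\le C(1+|z|)E_0 .
\end{equation}

\step{2}{Inner Variations} Fix $\xi\in C_c^\infty((0,T)\times\R^d;\R^d)$ and $n$, and evaluate $\xi$ and $f_h$ at time $nh$. For $|s|\le h$ and small $h$, define $\chi^n_s$ by $\chi_s^n(x+s\xi(x))=\chi^n(x)$. We claim that, uniformly in $n$ and $|s_1|,|s_2|\le h$,
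\begin{equation}\label{eq:expansion}
 J_h(\chi^n_{s_1},\chi^n_{s_2})=E_h(\chi^n)+\frac{s_1+s_2}2\,\mathcal A_n+\frac{(s_1-s_2)^2}{4h}\,\mathcal B_n+O(h^{3/2}),
\end{equation}
where
\[
 \mathcal A_n=\iint\nabla\xi:\big(2I-\tfrac12z\otimes z\big)Gf_h\,dz\,dx,\qquad
 \mathcal B_n=\iint\xi\cdot\big(\tfrac12z\otimes z-I\big)\xi\,Gf_h\,dz\,dx .
\]
Indeed, after a change of variables the left-hand side of~\eqref{eq:expansion} is the integral of $f_h$ against
\[
 G\Big(z+\frac{s_1\xi(x+\sqrt hz)-s_2\xi(x)}{\sqrt h}\Big)\det\big(I+s_1\nabla\xi(x+\sqrt hz)\big)\det\big(I+s_2\nabla\xi(x)\big).
\]
Up to an error $O(h^{3/2}e^{-|z|^2/8})$, which is controlled by~\eqref{eq:growth}, this equals
\[
 G+\frac{s_1-s_2}{\sqrt h}\xi\cdot\nabla G+s_1\nabla G\cdot(\nabla\xi\,z)+(s_1+s_2)G\,\nabla\cdot\xi+\frac{(s_1-s_2)^2}{2h}\xi\cdot\nabla^2G\,\xi .
\]
As $J_h$ is symmetric, we may average over the exchange of $s_1$ and $s_2$, which removes the second term. The claim follows from $\nabla G=-\frac12zG$ and $2\nabla^2G=(\frac12z\otimes z-I)G$.

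\step{3}{Lower Bounds for Both Halves} Comparing $\chi^{n+1}$ with $\chi^n_s$ for $s=h$ gives
\begin{equation}\label{eq:half1}
 2\big(E_h(\chi^n)-J_h(\chi^{n+1},\chi^n)\big)\ge-h\mathcal A_n-\tfrac h2\mathcal B_n-O(h^{3/2}).
\end{equation}
Next fix $\theta\in(0,1)$, let $n\ge1$, and put $\omega=\chi^n_{\theta h}$. By~\eqref{eq:bilinear}, the minimality $J_h(\chi^n,\chi^{n-1})\le J_h(\omega,\chi^{n-1})$ reads
\[
 \langle\omega-\chi^n,\chi^n-\chi^{n-1}\rangle\ge E_h(\chi^n)-J_h(\omega,\chi^n)=-\tfrac{\theta h}2\mathcal A_n-\tfrac{\theta^2h}4\mathcal B_n+O(h^{3/2}).
\]
By~\eqref{eq:bilinear} and~\eqref{eq:expansion}, we also have $\|\omega-\chi^n\|^2=\frac{\theta^2h}2\mathcal B_n+O(h^{3/2})$. The inequality $\|v\|^2\ge2\theta^{-1}\langle w,v\rangle-\theta^{-2}\|w\|^2$ now yields
\begin{equation}\label{eq:half2}
 \|\chi^n-\chi^{n-1}\|^2\ge-h\mathcal A_n-\tfrac{(1+\theta)h}2\mathcal B_n-O(\theta^{-2}h^{3/2}).
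\end{equation}
Insert~\eqref{eq:half1} and~\eqref{eq:half2} into~\eqref{eq:halves} and sum. Since $\xi$ vanishes near $t=0$ and $t=T$, we obtain
\begin{equation}\label{eq:summed}
 E_0-E_h(\chi_h(T))\ge-h\sum_{nh\le T}\big(2\mathcal A_n+(1+\tfrac\theta2)\mathcal B_n\big)-O(\theta^{-2}\sqrt h).
\end{equation}

\step{4}{The Limit Measure} Choose a sequence $h\downarrow0$ along which $E_h(\chi_h(T))$ tends to its upper limit $e$, and $f_h\,dt\,dx\,dz$ converges weakly-$*$ to a measure $\lambda$. By~\eqref{eq:growth}, test functions with Gaussian decay in $z$ are allowed. Let $\mu$ be the $(t,x)$-marginal of $G\lambda$. The energy bound gives $\mu=\mu_t\,dt$ with finite measures $\mu_t$.

By Lemma~\ref{lem:median}, $\chi_h$ is eventually constant near each point where $u\ne c$. Together with Lemma~\ref{lem:energy}(ii), this shows for a.e.\ $t$ that
\begin{equation}\label{eq:mu}
 \supp\mu_t\subset\Gamma_c(t),\qquad\mu_t\ge2c_0\Haus^{d-1}|_{\partial^*\Omega_c(t)} .
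\end{equation}

Let $0\le\zeta\in C_c^1((0,T)\times\R^d)$ and $F_h^\zeta(z)=\iint\zeta f_h\,dx\,dt$. By~\eqref{eq:growth}, these functions are locally bounded, and they are even and subadditive up to errors that are locally $O(\sqrt h)$. Their weak-$*$ limit $F^\zeta$ is therefore even and satisfies $F^\zeta(y+z)\le F^\zeta(y)+F^\zeta(z)$ for a.e.\ $(y,z)$. Averaging as in Step~1 gives
\[
 F^\zeta(z)\le C(z)\int GF^\zeta\,dy=C(z)\int\zeta\,d\mu,
\]
with $C(z)$ locally bounded. Hence $\lambda=f\,d\mu\,dz$ for some function $f$. As $\zeta$ is arbitrary, $f(t,x,\cdot)$ satisfies the assumptions of Lemma~\ref{lem:stress} for $\mu$-a.e.\ $(t,x)$. Let $\sigma(t,x)$ be the matrix defined there, so that $0\le\sigma\le2I$.

\step{5}{Conclusion} We have
\[
 h\sum_n\mathcal A_n\to\int\sigma:\nabla\xi\,d\mu,\qquad h\sum_n\mathcal B_n\to\int\xi\cdot(I-\sigma)\xi\,d\mu\le\int|\xi|^2\,d\mu .
\]
Letting $h\downarrow0$ and then $\theta\downarrow0$ in~\eqref{eq:summed}, we find for every $\xi$
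\[
 E_0-e\ge-\int\big(2\sigma:\nabla\xi+|\xi|^2\big)\,d\mu .
\]
By the Riesz representation theorem, there is $b\in L^2(\mu;\R^d)$ with
\[
 \int\sigma:\nabla\xi\,d\mu=-\int b\cdot\xi\,d\mu\quad\text{for all }\xi,\qquad\int|b|^2\,d\mu\le E_0-e .
\]
The identity holds on a.e.\ time slice. By~\eqref{eq:mu}, Lemma~\ref{lem:locality} applies at $\mu_t$-a.e.\ regular point and gives $\nu\cdot\sigma\nu=0$ and $b\cdot\nu=-\sigma:\nabla^2\psi$. Lemma~\ref{lem:stress} then forces $\sigma=I-\nu\otimes\nu$, so $b\cdot\nu=H$. Using~\eqref{eq:mu} once more,
\[
 E_0-e\ge\int|b|^2\,d\mu\ge2c_0\int_0^T\int_{\partial^*\Omega_c(t)}H^2\,d\Haus^{d-1}dt .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mbo}]
Let $c$ be a level for which the conclusions of Theorem~\ref{thm:identity} hold, and let $t\ge0$. Proposition~\ref{prop:diss} and~\eqref{eq:identity} give
\[
 \limsup_{h\downarrow0}E_h(\chi_h(t))\le2c_0P(\Omega_c(t)).
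\]
Since $|\Gamma_c(t)|=0$, Lemma~\ref{lem:median} shows $\chi_h(t)\to\chi_{\Omega_c(t)}$ in $L^1$. Lemma~\ref{lem:energy}(ii) gives the matching lower bound. The energies are monotone in $t$, and their limit is continuous by~\eqref{eq:identity}. So the convergence is locally uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
We use the following results of~\cite[Theorems~1.1, 1.8, and~1.9]{BK}. Before it fattens, the level-set flow $\Gamma_c$ coincides with the innermost and the outermost flow, that is, with the space-time boundaries of both $\{u\le c\}$ and $\{u\ge c\}$. It is the support of a multiplicity one Brakke flow. It is a smooth mean curvature flow outside a closed set $\Sigma$ of parabolic Minkowski dimension at most one.

By the first statement, $u-c$ has opposite signs on the two sides of the smooth part. So all points outside $\Sigma$ are regular, and $P(\Omega_c(t))=\Haus^2(\Gamma_c(t))$ for each $t<T$. Huisken's monotonicity formula gives $\Haus^2(\Gamma_c(t)\cap B_r(x))\le Cr^2$. In particular $|\Gamma_c(t)|=0$, and Proposition~\ref{prop:diss} shows that $H$ is square integrable.

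Fix $t<T$. For small $r$, the part of $\Sigma$ up to time $t$ is covered by $Cr^{-3/2}$ parabolic cylinders of radius $r$. Choose a smooth $0\le\phi\le1$ that vanishes on these cylinders, equals $1$ outside their fourfold enlargements, and satisfies $|\nabla\phi|^2+|\partial_s\phi|\le Cr^{-2}$. Then
\[
 \sup_{s\le t}\int_{\Gamma_c(s)}(1-\phi)\,d\Haus^2+\int_0^t\int_{\Gamma_c(s)}\big(|\nabla\phi|^2+|\partial_s\phi|\big)\,d\Haus^2ds\le Cr^{1/2}.
\]
On the smooth part,
\[
 \frac d{ds}\int_{\Gamma_c(s)}\phi\,d\Haus^2=\int_{\Gamma_c(s)}\big(\partial_s\phi+H\nu\cdot\nabla\phi-\phi H^2\big)\,d\Haus^2 .
\]
Integrating and letting $r\downarrow0$ gives~\eqref{eq:identity}. We conclude as in the proof of Theorem~\ref{thm:mbo}.
\end{proof}

\section{Properties of Energies and Curvatures}\label{sec:properties}

The first two lemmas collect standard facts.

\begin{lemma}[Convergence of the Filters]\label{lem:median}
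For $u_0\in\X$, both median filters are well defined in $\X$ and converge to $u$ uniformly on $\R^d\times[0,T]$ for each $T$. The scheme~\eqref{eq:mbo} satisfies $\chi^n=\chi_{\{u^n>c\}}$, with $u^n$ given by~\eqref{eq:classical}.
\end{lemma}

\begin{proof}
The median of a bounded continuous function is unique, and $\med_h$ is $1$-Lipschitz in the supremum norm~\cite[Section~7]{KL}. It maps $\X$ to itself, because a ball not containing $x$ has less than half of the mass of $G_h(x-\cdot)$. Uniqueness gives $\{\med_hv>c\}=\{G_h*\chi_{\{v>c\}}>\frac12\}$, cf.~\cite{EGL}. The convergence of~\eqref{eq:classical} is the classical convergence theorem for thresholding~\cite{Evans,BG,IPS}.

Equation~\eqref{eq:continuous} is an ordinary differential equation in $\X$ with Lipschitz right-hand side. By Duhamel's formula and Gr\"onwall's inequality, its solution is a $1$-Lipschitz function of $u_0$, and so is $u$ by the comparison principle. The convergence for smooth $u_0$ is \cite[Proposition~1]{KL}, and it extends to $\X$ by density.
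\end{proof}

\begin{lemma}[Energy Inequalities]\label{lem:energy}
For integrable functions the following holds.
\begin{enumerate}
\item[(i)] $E_h(v)\le E(v)$.
\item[(ii)] If $v_h\to v$ in $L^1$, then $\liminf_{h\downarrow0}E_h(v_h)\ge E(v)$. This remains true with a weight $0\le\zeta\in C_c(\R^d)$ in the $x$-integral on both sides. In particular $E_h(v)\to E(v)$.
\item[(iii)] $J_h(v,w)\ge E_{4h}(w)$ and $2J_h(v,w)\ge E_h(v)+E_h(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $J_h(v,w)=h^{-1/2}\iint G(z)|v(x)-w(x+\sqrt hz)|\,dx\,dz$ and $\int G(z)|z\cdot p|\,dz=2c_0|p|$. So (i) follows from the bound $\int|v(x+\sqrt hz)-v(x)|\,dx\le\sqrt h\int|z\cdot\nabla v|$. For (ii), the difference quotients of $v_h$ in direction $z$ converge to $z\cdot\nabla v$ as distributions, and we apply Fatou's lemma in $z$.

The first inequality in (iii) follows by averaging over $\pm z$ and using the triangle inequality. For characteristic functions, the second is the second identity in~\eqref{eq:bilinear}. The general case follows from the layer-cake formula.
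\end{proof}

\begin{lemma}[Non-local Curvature]\label{lem:curvature}
If $x_0\in\Gamma_c(t)$ satisfies~\eqref{eq:balls} with balls of radius $\rho$, then $|H_h[u](x_0)|\le C/\rho$ for all $h$, where $C=C(d)$. If $x_0$ is regular, then $H_h[u](x_0)\to2c_0H$ as $h\downarrow0$.
\end{lemma}

\begin{proof}
Let $x_0=0$, and let the normal be $e_d$. In the first case, $\sign(c-u(y))=-\sign y_d$ outside the set $\{2\rho|y_d|\le|y|^2\}$. In polar coordinates one sees that this set has $G_h$-mass at most $C\sqrt h/\rho$.

In the second case, let $q(y')=-\psi(y',0)$, a quadratic form with $\tr\nabla^2q=H$. For each $\eta>0$ we have $\sign(c-u(y))=\sign(q(y')-y_d)$ for all small $y$ with $|y_d-q(y')|>\eta|y'|^2$. The remaining points have $G_h$-mass at most $C\eta\sqrt h+o(\sqrt h)$. Writing $G^k$ for the Gaussian $G$ in $k$ variables, we get
\[
 \lim_{h\downarrow0}H_h[u](0)=\lim_{h\downarrow0}\frac4{\sqrt h}\int G^{d-1}(z')\int_0^{\sqrt h\,q(z')}G^1(s)\,ds\,dz'=4G^1(0)\tr\nabla^2q=2c_0H .\qedhere
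\]
\end{proof}

The next lemma is a version of the locality of mean curvature, cf.~\cite{Schaetzle} for integral varifolds.

\begin{lemma}[Locality]\label{lem:locality}
Let $\mu$ be a finite measure on $\R^d$, $b\in L^1(\mu;\R^d)$, and $\sigma$ a Borel field of symmetric matrices with $0\le\sigma\le2I$. Suppose that
\[
 \int\sigma:\nabla\xi\,d\mu=-\int b\cdot\xi\,d\mu\quad\text{for all }\xi\in C_c^1(\R^d;\R^d).
\]
Then $\mu$-a.e.\ $x_0$ has the following property. If $\psi$ is a polynomial with $\psi(x)=o(|x-x_0|^2)$ for $x\in\supp\mu$, then at $x_0$
\[
 \nabla\psi\cdot\sigma\nabla\psi=0,\qquad b\cdot\nabla\psi=-\sigma:\nabla^2\psi .
\]
\end{lemma}

\begin{proof}
Let $x_0$ be a Lebesgue point of $\sigma$ and $b$ with $\liminf_{r\downarrow0}r^{-d}\mu(B_r(x_0))>0$. This holds $\mu$-a.e. Then there is a sequence $r\downarrow0$ with
\[
 m:=\mu(B_{2r}(x_0))\le2^{d+1}\mu(B_r(x_0)).
\]
Let $\phi$ be a cut-off function for $B_r(x_0)$ in $B_{2r}(x_0)$ with $|\nabla\phi|\le2/r$, and put $Q=\int\phi^2\,\nabla\psi\cdot\sigma\nabla\psi\,d\mu$. Test with $\xi=\phi^2\psi\nabla\psi$ and use the Cauchy--Schwarz inequality for the form $\sigma$. This gives
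\[
 Q=-\int\Big(2\phi\psi\,\nabla\phi\cdot\sigma\nabla\psi+\phi^2\psi\,(\sigma:\nabla^2\psi+b\cdot\nabla\psi)\Big)d\mu\le o(r)\sqrt{Qm}+o(r^2)m .
\]
Hence $Q=o(r^2)m$. Testing with $\xi=\phi^2\nabla\psi$ now gives
\[
 \int\phi^2(\sigma:\nabla^2\psi+b\cdot\nabla\psi)\,d\mu=-2\int\phi\,\nabla\phi\cdot\sigma\nabla\psi\,d\mu=O\big(r^{-1}\sqrt{Qm}\big)=o(m).
\]
Divide both estimates by $\int\phi^2\,d\mu\ge2^{-d-1}m$ and let $r\downarrow0$.
\end{proof}

\begin{lemma}[Positivity and Rigidity of the Stress]\label{lem:stress}
Let $f\colon\R^d\to[0,\infty)$ be even, with $\int Gf=1$, $\int|z|^2Gf<\infty$, and $f(y+z)\le f(y)+f(z)$ for a.e.\ $(y,z)$. Put
\[
 \sigma=\int\big(2I-\tfrac12z\otimes z\big)G(z)f(z)\,dz .
\]
Then $0\le\sigma\le2I$. If $\nu\cdot\sigma\nu=0$ for a unit vector $\nu$, then $\sigma=I-\nu\otimes\nu$.
\end{lemma}

\begin{proof}
The upper bound is clear. Let $\nu$ be any unit vector, and choose coordinates with $\nu=e_d$. Put $\gamma=G^1$ and $\bar f(s)=\int G^{d-1}(z')f(z',s)\,dz'$, which is an even function. Then
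\begin{align*}
 \nu\cdot\sigma\nu&=2\int_0^\infty\big(2\gamma(s)+s\gamma'(s)\big)\bar f(s)\,ds\\
 &=2\int_0^\infty\!\!\int_0^\infty-\gamma'(a+b)\big(\bar f(a)+\bar f(b)-\bar f(a+b)\big)\,da\,db .
\end{align*}
Let $Y_1,Y_2,Y_3$ be independent standard Gaussian vectors in $\R^{d-1}$. Their differences have density $G^{d-1}$. So the last bracket is the expectation of
\[
 f(Y_1-Y_2,a)+f(Y_2-Y_3,b)-f(Y_1-Y_3,a+b).
\]
The pair $(Y_1-Y_2,Y_2-Y_3)$ has a positive density, and $-\gamma'>0$ on $(0,\infty)$. Hence $\nu\cdot\sigma\nu\ge0$.

If equality holds, then $f(y+z)=f(y)+f(z)$ for a.e.\ $y,z$ in the half-space $\{z_d>0\}$. Differentiating in $y$ in the sense of distributions shows that $\nabla f$ is constant there. So $f$ is linear on the half-space. As $f$ is non-negative, even, and normalized, $f(z)=|z_d|/(2c_0)$. For this function $\sigma=I-\nu\otimes\nu$.
\end{proof}

\section{Construction of Initial Conditions}\label{sec:initial}

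It remains to justify the reduction to~\eqref{eq:prepared}. The construction is similar to~\cite[Lemma~2.1]{ES4}.

\begin{lemma}\label{lem:prepared}
It suffices to prove Theorem~\ref{thm:identity} for $u_0\ge0$ satisfying~\eqref{eq:prepared}.
\end{lemma}

\begin{proof}
By Sard's theorem, countably many bounded open intervals $U$, with $\overline U$ consisting of positive regular values of $u_0$, cover almost all of $(0,\infty)$. Fix such a $U$. Choose a smooth $\Theta$ that vanishes to the left of $U$, with $\Theta'>0$ in $U$, $\Theta'=0$ outside $U$, and $\Theta''$ changing sign only once.

The viscosity solution with initial datum $\Theta(u_0)$ is $\Theta(u)$, see~\cite[Theorem~2.8]{ES1}. Its level sets at height $\Theta(c)$ are those of $u$ at height $c\in U$, and $\Theta$ is a diffeomorphism on $U$. So we only need to check~\eqref{eq:prepared} for $\Theta(u_0)$.

On the compact set $u_0^{-1}(\overline U)$ we have $|\nabla u_0|\ge a>0$, and the level sets have uniformly bounded area. This gives the second condition. For the first, let $\beta(s)=s/\sqrt{\eps^2+s^2}$. On $[0,\infty)$ we have $0\le\beta\le1$ and $s\beta'\le1$, and $\beta'$ is decreasing. The vector field in question is
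\[
 \beta\big(\Theta'(u_0)|\nabla u_0|\big)\frac{\nabla u_0}{|\nabla u_0|}.
\]
Its divergence is supported in $u_0^{-1}(\overline U)$ and bounded by $C+C\beta'(a\Theta'(u_0))|\Theta''(u_0)||\nabla u_0|$, with $C$ independent of $\eps$. By the coarea formula, its $L^1$ norm is at most
\[
 C+C\int_U\beta'(a\Theta')|\Theta''|\,dc\le C+\frac{2C}a .\qedhere
\]
\end{proof}

\end{document}
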